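\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\cc}{\curvearrowright}
\newcommand{\eps}{\varepsilon}
\newcommand{\emp}{\operatorname{emp}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title[Mixing actions with minimal self-joinings]{Non-amenable exact groups have mixing actions with minimal self-joinings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a countable group that is exact and non-amenable, for instance a non-amenable linear or hyperbolic group. We construct a free measure preserving action of $\Gamma$ that is mixing of all orders and has minimal self-joinings of all orders. It can be chosen disjoint from any action given in advance. The construction uses Riesz products to force error-correcting codewords onto a random family of finite subsets of $\Gamma$.

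The only non-trivial factors of this action are its quotients by finite normal subgroups. It follows that $\Gamma$ has a free prime action if and only if it has no non-trivial finite normal subgroup.
\end{abstract}
\maketitle

\section{Introduction}

Fix a countably infinite group $\Gamma$ and a measure preserving action $\bm a=\Gamma\cc(X,\mu)$ on a standard probability space. How few factors can $\bm a$ have? If $\bm a$ is free, then each non-trivial finite normal subgroup $N$ of $\Gamma$ contributes the factor $X/N$, which is not free. Tucker-Drob \cite{TD} showed that for mixing actions this is the only way in which freeness can fail. He deduced that $\Gamma$ has a non-trivial action all of whose non-trivial factors are free exactly when $\Gamma$ has no non-trivial finite normal subgroup. The witness is the Bernoulli shift, which has a great many factors. We show that, for a large class of groups, the finite normal subgroups can be made to account for \emph{all} the factors.

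Factors and automorphisms are both controlled by self-joinings, that is, by invariant measures on $X\times X$ with both marginals equal to $\mu$. Some self-joinings are unavoidable. One is $\mu\times\mu$. For $s\in\Gamma$ let $\Delta_s$ be the image of $\mu$ under $x\mapsto(x,sx)$. Then each finite conjugacy class $O$ gives the self-joining $\Delta_O=|O|^{-1}\sum_{s\in O}\Delta_s$.

\begin{definition}
The action $\bm a$ has \emph{minimal self-joinings of all orders} if
\begin{enumerate}
\item every self-joining on $X\times X$ is a countable convex combination of $\mu\times\mu$ and the measures $\Delta_O$, where $O$ ranges over the finite conjugacy classes of $\Gamma$;
\item for every $n$, the only $n$-fold self-joining with pairwise independent coordinates is $\mu^n$.
\end{enumerate}
\end{definition}

For weakly mixing actions of groups whose finite conjugacy classes are central, this is the usual notion \cite{Ru,dJR}. For an ICC group it says that in any ergodic joining of copies of $\bm a$, the copies that are not identical are independent.

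Rudolph \cite{Ru} constructed the first such action of $\mathbb Z$, building on Ornstein's random rank one transformation \cite{Or}, and derived from it a long list of counterexamples. Cutting and stacking has since produced examples for other particular amenable groups; see \cite{Ki,Da} and the references there. Further examples come from homogeneous dynamics \cite{Ra}. Neither source is available for a general non-amenable group, and the Bernoulli, Gaussian and Poisson constructions, which are available, come with continuous families of self-joinings. Even free \emph{prime} actions, those with no factors other than the trivial one and the action itself, have been constructed only for special groups. Amrutam, Dudko, Jiang and Skalski \cite{ADJS} recently obtained prime, pointwise weakly mixing actions of free groups.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a countable non-amenable exact group and let $\bm b$ be any measure preserving action of $\Gamma$. Then $\Gamma$ has a free measure preserving action $\bm a$ such that
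\begin{enumerate}
\item $\bm a$ is mixing of all orders, and its Koopman representation on $L^2_0$ is the countably infinite multiple of the regular representation;
\item $\bm a$ has minimal self-joinings of all orders;
\item $\bm a$ is disjoint from $\bm b$.
\end{enumerate}
\end{theorem}

Exact groups include all linear groups \cite{GHW} and all hyperbolic groups \cite[Chapter 5]{BO}. The theorem therefore applies to $\mathrm{SL}_n(\mathbb Z)$ for $n\ge2$, to hyperbolic groups with property (T), and to $\mathbb F_2\times\mathbb F_2$. It says nothing about amenable groups or non-exact groups.

\begin{corollary}\label{cor:factors}
Let $\bm a=\Gamma\cc(X,\mu)$ be as in Theorem \ref{thm:main}. Every non-trivial invariant $\sigma$-algebra consists of the $N$-invariant sets, for some finite normal subgroup $N$ of $\Gamma$. Every measure preserving transformation commuting with $\bm a$ is given by an element of the center of $\Gamma$.
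\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:factors} from Theorem \ref{thm:main}]
Let $E$ be the conditional expectation onto an invariant $\sigma$-algebra. Applying (2) to the relatively independent self-joining over it gives
\[
Ef=a_\infty\int f\,d\mu+\sum_{s\in\Gamma}a_s\,f\circ s^{-1},
\]
where the coefficients are non-negative and sum to $1$, and $a=(a_s)_{s\in\Gamma}$ is a class function. By freeness the measures $\mu\times\mu$ and $\Delta_s$ are mutually singular, so the coefficients are unique. Hence $E^2=E$ gives $a*a=a$. Either $a=0$ and the $\sigma$-algebra is trivial, or $a$ is an idempotent probability measure. In the second case $a$ is uniform on a finite subgroup, which is normal because $a$ is a class function.

The graph of a commuting transformation carries an ergodic self-joining. This must be some $\Delta_O$, and $\Delta_O$ is carried by a graph only when $|O|=1$.
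\end{proof}

\begin{corollary}\label{cor:tfae}
For a countable non-amenable exact group $\Gamma$ the following are equivalent.
\begin{enumerate}
\item $\Gamma$ has a free mixing prime action.
\item $\Gamma$ has a free prime action.
\item The non-trivial factors of the Bernoulli shift of $\Gamma$ are all free.
\item The only finite normal subgroup of $\Gamma$ is the trivial one.
\end{enumerate}
\end{corollary}

\begin{proof}
Corollary \ref{cor:factors} gives (4)$\Rightarrow$(1), and (1)$\Rightarrow$(2) is clear. The factors $X/N$ give (2)$\Rightarrow$(4). The equivalence of (3) and (4) is proved in \cite{TD}.
\end{proof}

An action disjoint from a countable product is disjoint from each term, so transfinite induction gives the following.

\begin{corollary}
Every countable non-amenable exact group has uncountably many pairwise disjoint free mixing actions with minimal self-joinings of all orders. They can all be taken spectrally isomorphic to the Bernoulli shift and disjoint from it.
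\end{corollary}

The action in Theorem \ref{thm:main} is a limit of shift-invariant measures. At each step we fix a finite window $B$, a much larger finite set $C$, and a sparse random set of \emph{hubs} in $\Gamma$. For each hub $h$ we force the patterns seen in the windows $hcB$, $c\in C$, to spell a word in a small code. A typical site is subject to many such constraints. They are nevertheless consistent, because non-amenability lets us arrange that in any \emph{finite} set of hubs most of the windows are far from each other. In a self-joining, a correlation between the two copies then forces the second copy to have a hub with the same codeword in essentially the same place.

{\bf Sources of the method.} Controlling joinings by pseudo-random words is the idea of Ornstein and Rudolph. The constraints form a code on an expanding graph in the sense of Tanner \cite{Ta} and Sipser and Spielman \cite{SS}. The use of non-amenability to solve overdetermined invariant systems of equations is suggested by Bartholdi's work \cite{Ba}. Lemma \ref{lem:shape} begins with an argument of Thom \cite{Th}. Lemma \ref{lem:hubs} uses loop erasure and the easy direction of operator norm localization \cite{Sa}.

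\section{Preliminary Definitions and Notation}

From now on $\Gamma$ is a countable non-amenable exact group with identity $e$. We use exactness in the form of property A \cite[Theorem 5.1.6]{BO}: for every finite $E\subseteq\Gamma$ there are a finite $D\subseteq\Gamma$ and probability measures $\rho_h$ on $hD$, for $h\in\Gamma$, such that
\begin{equation}\label{eq:A}
\|\rho_h-\rho_{h'}\|\le1\quad\text{whenever }h^{-1}h'\in E .
\end{equation}
Here and below, distances between measures are taken in the $\ell^1$ norm $\|\cdot\|$. For a finitely supported function $a$ on $\Gamma$, we write $\|a\|_*$ for its norm as a convolution operator on $\ell^2(\Gamma)$. If $0\le a\le a'$ then $\|a\|_*\le\|a'\|_*$.

A \emph{neighborhood} is a finite symmetric set $W\subseteq\Gamma$ containing $e$. A set $T$ is \emph{$W$-separated} if $t^{-1}t'\notin W$ for all distinct $t,t'\in T$.

For a finite set $A$, the group acts on $A^\Gamma$ by $(\gamma x)(t)=x(\gamma^{-1}t)$. An \emph{invariant measure} is an invariant Borel probability measure. Given a finite $U\subseteq\Gamma$, a function on $A^\Gamma$ is \emph{$U$-local} if it depends only on the coordinates in $U$. It is \emph{local} if it is $U$-local for some finite $U$. Two measures \emph{agree on $U$} if they give the same integral to all $U$-local functions. For a function $f$, an element $h\in\Gamma$ and a finite set $S\subseteq\Gamma$ we put
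\[
f_h(x)=f(h^{-1}x),\qquad f_S=\prod_{h\in S}f_h .
\]
If $f$ is $D$-local then $f_h$ is $hD$-local.

A \emph{joining} of several actions is an invariant measure on their product with the given marginals. Two actions are \emph{disjoint} if their only joining is the product measure. An action is \emph{mixing of all orders} if $\mu(\bigcap_{i\le n}\gamma_iX_i)\to\prod_{i\le n}\mu(X_i)$ whenever $\gamma_i^{-1}\gamma_j\to\infty$ for all $i\ne j$. We will use the result of \cite{TD} that a faithful mixing action of a countably infinite group is free.

For a word $z=(z_1,\dots,z_N)$ over a finite set $R$, let $\emp(z)=N^{-1}\sum_i\delta_{z_i}$. For two words $u,v$ of the same length, $\emp(u,v)$ is the empirical distribution of the pairs $(u_i,v_i)$. If the $z_i$ are independent random variables, then Hoeffding's inequality, applied to each function $R\to\{\pm1\}$, gives
\begin{equation}\label{eq:hoeff}
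\mathbb P\bigl(\|\emp(z)-\mathbb E\emp(z)\|>\eps\bigr)\le2^{|R|}e^{-\eps^2N/2}.
\end{equation}

\section{Tame Measures}

The following form of independence is preserved at each step of the construction. The important point is that $W$ does not depend on $|T|$.

\begin{definition}\label{def:tame}
An invariant measure $\mu$ on $A^\Gamma$ is \emph{tame} if for every finite $B\subseteq\Gamma$ and every $M\ge1$ there is a neighborhood $W=W_\mu(B,M)$ such that
\[
\int G\prod_{t\in T}F^t\,d\mu=0
\]
whenever
\begin{enumerate}
\item $T$ is a non-empty finite $W$-separated set;
\item each $F^t$ is $tB$-local and has mean zero;
\item $G$ is $U$-local, where $|U|\le M|T|$ and $U\cap TW=\emptyset$.
\end{enumerate}
\end{definition}

Taking $G=1$, we see that the restrictions $x|_{tB}$ are jointly independent as $t$ ranges over a $W_\mu(B,1)$-separated set.

\begin{lemma}\label{lem:product}
Let $m$ be a product measure $m_0^\Gamma$ on $\{0,1\}^\Gamma$. Then $m$ is tame, and if $\mu$ is tame then so is $\mu\times m$.
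\end{lemma}

\begin{proof}
Take $W\supseteq W_\mu(B,M)\cup B\cup BB^{-1}$. The sets $U$ and $tB$, $t\in T$, are then pairwise disjoint. So we may integrate each factor over $m$ separately and apply the tameness of $\mu$. The first assertion is the case of a one-letter alphabet $A$.
\end{proof}

\begin{lemma}\label{lem:riesz}
Let $\mu$ be tame, let $f\ge-1$ be a local function, and let $K>0$. Suppose that
\begin{equation}\label{eq:star}
\int Gf_S\,d\mu=0\quad\text{whenever $G$ is $U$-local and }|S|>K|U| .
\end{equation}
Then there is a tame invariant measure $\nu$ such that, for each local function $G$,
\begin{equation}\label{eq:riesz}
\int G\,d\nu=\int G\prod_{h\in\Lambda}(1+f_h)\,d\mu=\sum_{S\subseteq\Lambda}\int Gf_S\,d\mu
\end{equation}
for all sufficiently large finite $\Lambda\subseteq\Gamma$. The measures $\nu$ and $\mu$ agree on every $U$ with $K|U|<1$.
\end{lemma}

\begin{proof}
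Let $f$ be $D$-local, with $e\in D$. By \eqref{eq:star} with $U=\emptyset$, each $f_S$ with $S\neq\emptyset$ has mean zero. So $\prod_{h\in\Lambda}(1+f_h)$ is a probability density. Given a neighborhood $E_0$ and $M\ge1$, we will use the following \emph{scales}. Put $W_j=W_\mu(E_jD,M)$, and let $E_{j+1}$ be a neighborhood containing $E_j\cup W_jD^{-1}$. Then $W_j\subseteq E_{j+1}$, and
\begin{equation}\label{eq:gap}
h\notin tE_{j+1}\quad\Longrightarrow\quad hD\cap tW_j=\emptyset .
\end{equation}

\emph{Existence of $\nu$.} Fix a non-empty finite $U$ and put $r=\lceil K|U|\rceil$. Use the scales with $E_0=\{e\}$ and $M=|U|+r|D|$. We claim that $\int Gf_S\,d\mu=0$ for all $U$-local $G$ unless $S\subseteq UE_r$. By \eqref{eq:star} we may assume $|S|\le r$. If $t\in S\setminus UE_r$, then $S$ misses one of the shells $t(E_{j+1}\setminus E_j)$, $0\le j<r$. The function $f_{S\cap tE_j}$ is $tE_jD$-local with mean zero. The function $Gf_{S\setminus tE_j}$ is local on a set of size at most $M$ that misses $tW_j$. Tameness with $T=\{t\}$ proves the claim.

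Thus the right side of \eqref{eq:riesz} is the same for all $\Lambda\supseteq UE_r$. It defines a probability measure $\nu$, which is invariant because $\mu$ is. The last assertion of the lemma follows from \eqref{eq:star}.

\emph{Tameness of $\nu$.} Given $B$ and $M$, put
\[
L=\lceil K(M+|B|)\rceil,\qquad r=2L,\qquad M'=2r\,(M+|B|+L|D|).
\]
Choose a neighborhood $E_0\supseteq B$ so large that \eqref{eq:riesz} holds for all $B$-local functions whenever $\Lambda\supseteq E_0$. Use the scales determined by $E_0$ and $M'$. We show that $W=E_r^2$ works for $\nu$.

Let $T,F^t,G,U$ be as in Definition \ref{def:tame}, with each $F^t$ of $\nu$-mean zero. The sets $tE_r$, $t\in T$, are disjoint from each other and from $U$. Take a large finite $\Lambda\supseteq TE_r$. We must show that the numbers
\[
I(S)=\int G\,f_S\prod_{t\in T}F^t\,d\mu\qquad(S\subseteq\Lambda)
\]
sum to zero. By \eqref{eq:star}, $I(S)=0$ if $|S|>L|T|$.

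For $t\in T$, let $j(t,S)$ be the largest $j<r$ such that $S$ misses $t(E_{j+1}\setminus E_j)$. If there is no such $j$, leave it undefined; in that case $|S\cap tE_r|\ge r$. If $j(t,S)$ is undefined for every $t$ then $I(S)=0$. Otherwise let $j$ be the value taken most often (the least such, in case of a tie), and let $T_0=\{t:j(t,S)=j\}$. Changing $S$ inside $T_0E_j$ changes none of the values $j(t,S)$. So the remaining sets $S$ are partitioned into classes
\[
\{S^\circ\cup R:R\subseteq T_0E_j\},\qquad\text{where }S^\circ\cap T_0E_{j+1}=\emptyset .
\]
It suffices to show that $I$ sums to zero over each class. This is clear if $|S^\circ|>L|T|$. Otherwise $j(t,S^\circ)$ is undefined for at most half of the $t\in T$, so $|T_0|\ge|T|/2r$. The sum over the class is $\int G'\prod_{t\in T_0}\widetilde F^t\,d\mu$, where
\[
\widetilde F^t=F^t\prod_{h\in tE_j}(1+f_h),\qquad G'=G\,f_{S^\circ}\prod_{t\in T\setminus T_0}F^t .
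\]
Each $\widetilde F^t$ is $tE_jD$-local, and $\int\widetilde F^t\,d\mu=\int F^t\,d\nu=0$ by the choice of $E_0$. The function $G'$ is local on $U\cup S^\circ D\cup(T\setminus T_0)B$. This set has at most $M'|T_0|$ elements, and it misses $T_0W_j$ by \eqref{eq:gap} and the choice of $W$. Since $T_0$ is $W_j$-separated, the integral vanishes by the tameness of $\mu$.
\end{proof}

\section{Cells, Hubs and Codes}

For a neighborhood $W$ and a finite set $C\subseteq\Gamma$, define
\begin{equation}\label{eq:a}
a(s)=\bigl|\{(c,c')\in C\times C:c^{-1}sc'\in W\}\bigr|=(1_C*1_W*1_{C^{-1}})(s).
\end{equation}
Then $a(s^{-1})=a(s)$, and $a(h^{-1}h')$ counts the $W$-close pairs of points between the \emph{cells} $hC$ and $h'C$. Let $Z(W)$ be the union of the finite conjugacy classes that meet $W$. It is again a neighborhood.

\begin{lemma}\label{lem:shape}
Let $W,W'$ be neighborhoods and let $\beta>0$. There is a non-empty finite $W'$-separated set $C$, commuting elementwise with $Z(W)$, such that
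\[
\|1_C\|_*\le\beta|C|\qquad\text{and}\qquad a(s)\le\beta|C|\ \text{ for all }s\notin Z(W).
\]
\end{lemma}

Since $|C|^{1/2}\le\|1_C\|_*$, any such set has $|C|\ge\beta^{-2}$.

\begin{proof}
The centralizer $\Gamma_0$ of $Z(W)$ has finite index, so it is non-amenable. By Kesten's theorem, the uniform measure $\sigma$ on some finite symmetric $F\subseteq\Gamma_0$ has $\|\sigma\|_*<1$. The non-zero values of $\sigma^{*n}$ lie in the $n+1$ intervals $(|F|^{-i-1},|F|^{-i}]$, $0\le i\le n$. One of the corresponding level sets $C_0$ has mass at least $1/(n+1)$, and then $1_{C_0}/|C_0|\le(n+1)|F|\,\sigma^{*n}$. Hence for any $\beta_0>0$ we can find $C_0\subseteq\Gamma_0$ with $\|1_{C_0}\|_*\le\beta_0|C_0|$.

Fix a small $\eta>0$ and an integer $\ell\ge\eta^{-2}$. By B.~H.~Neumann's lemma, $\Gamma_0$ is not a finite union of cosets of subgroups of infinite index. So we can choose $g_1,\dots,g_\ell\in\Gamma_0$ successively such that the sets $C_0g_i$ are disjoint and, for each $w\in W\setminus Z(W)$, the conjugates $g_iwg_i^{-1}$ are distinct. Let $C_1=\bigcup_iC_0g_i$. Then $\|1_{C_1}\|_*\le\beta_0|C_1|$.

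Let $s\notin Z(W)$ and $w\in W$, and consider the pairs $(c,c')\in C_1\times C_1$ with $c^{-1}sc'=w$. A pair with $c=c'=c_0g_i$ can occur only if $w\notin Z(W)$, and then $g_iwg_i^{-1}=c_0^{-1}sc_0$ determines $i$ from $c_0$. So there are at most $|C_0|\le\eta^2|C_1|$ pairs with $c=c'$.

Each element of $C_1$ lies in at most two of the pairs with $c\ne c'$. Keep each element of $C_1$ independently with probability $\eta$. By the bounded differences inequality, the probability that more than $2\eta^2|C_1|$ of these pairs survive is at most $\exp(-\eta^4|C_1|/2)$. Only $|W||C_1|^2$ choices of $(s,w)$ give any pair at all, and $|C_1|\ge\beta_0^{-2}$. So if $\beta_0$ is small, there is $C_2\subseteq C_1$ with $|C_2|\ge\eta|C_1|/2$ in which at most $2\eta^2|C_1|$ such pairs survive, for every $(s,w)$.

Let $C$ be a maximal $W'$-separated subset of $C_2$. Then $|C|\ge\eta|C_1|/2|W'|$, so
\[
\|1_C\|_*\le\frac{2|W'|\beta_0}{\eta}|C|,\qquad a(s)\le6\eta|W||W'||C|\quad(s\notin Z(W)).
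\]
Choose first $\eta$ and then $\beta_0$ small enough.
\end{proof}

The next lemma is the only place where exactness is used.

\begin{lemma}\label{lem:hubs}
Let $W$ be a neighborhood and let $k,\alpha,\eps>0$. The following holds for all sufficiently small $\beta>0$. Suppose that $N=|C|>k$ and $\|1_C\|_*\le\beta N$. Let $m$ be the product measure on $\{0,1\}^\Gamma$ under which each coordinate equals $1$ with probability $\theta=k/N$. Then there is a local function $g:\{0,1\}^\Gamma\to\{0,1\}$ such that
\begin{enumerate}
\item $g(\omega)\le\omega(e)$ and $\int g\,dm\ge(1-\eps)\theta$;
\item for every $\omega$ and every finite set $S\subseteq\{h:g_h(\omega)=1\}$,
\[
\sum_{h,h'\in S,\ h\ne h'}a(h^{-1}h')\le\alpha N|S| .
\]
\end{enumerate}
\end{lemma}

We call the elements $h$ with $g_h(\omega)=1$ the \emph{hubs} of $\omega$.

\begin{proof}
Let $D$ and $\rho_h$ be as in \eqref{eq:A}, with $E$ the support of $a$. Put $b(h,h')=2a(h^{-1}h')/\alpha N$ for $h\ne h'$, and $b(h,h)=0$. The weight of a walk is the product of $b$ over its steps. A \emph{cycle at $h$} is a closed walk $\gamma$ from $h$, of some length $|\gamma|\ge2$, that visits $|\gamma|$ distinct points. Let
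\[
Y_h(\omega)=\sum_\gamma2^{|\gamma|}\operatorname{weight}(\gamma),
\]
the sum being over the cycles at $h$ of length at most $|D|$ that lie in $\{\omega=1\}$. Let $g(\omega)=1$ if $\omega(e)=1$ and $Y_e(\omega)\le1$, and $g(\omega)=0$ otherwise. This function is local.

By \eqref{eq:a}, $\|a\|_*\le|W|\beta^2N^2$ and $\|a\|_2\le|W|\beta N^{3/2}$. Hence for $\ell\ge2$,
\[
a^{*\ell}(e)\le\|a\|_*^{\ell-2}\|a\|_2^2\le|W|^\ell\beta^{2\ell-2}N^{2\ell-1}.
\]
It follows that
\[
\mathbb E\bigl(Y_e\mid\omega(e)=1\bigr)\le\sum_{\ell\ge2}\Bigl(\frac4{\alpha N}\Bigr)^{\ell}\theta^{\ell-1}a^{*\ell}(e)\le\sum_{\ell\ge2}\Bigl(\frac{4|W|}\alpha\Bigr)^{\ell}(k\beta^2)^{\ell-1}.
\]
For small $\beta$ this is at most $\eps$, and Markov's inequality gives (1).

Next let $V$ be a set of at most $|D|$ hubs. We claim that for each $h\in V$, the closed walks at $h$ inside $V$, including the empty walk, have total weight at most $2$. We argue by induction on $|V|$. Consider a closed walk that returns to $h$ only at its last step. By loop erasure, it consists of a cycle $\gamma$ at $h$ together with a closed walk in $V\setminus\{h\}$ attached at each of the other $|\gamma|-1$ points of $\gamma$. By induction these walks have total weight at most $Y_h/2\le1/2$. Every closed walk at $h$ is a concatenation of such walks, which proves the claim.

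Thus the symmetric matrix $b_V=b|_{V\times V}$ satisfies $\sum_n\operatorname{tr}(b_V^n)<\infty$, so its operator norm is less than $1$.

Finally let $S$ be any finite set of hubs. For $z\in\Gamma$ put $\psi_z(h)=1_S(h)\rho_h(z)^{1/2}$. This vector is supported on $S\cap zD^{-1}$, a set of at most $|D|$ hubs. If $h,h'\in S$ and $b(h,h')\ne0$, then $\sum_z\psi_z(h)\psi_z(h')\ge\sum_z\min(\rho_h(z),\rho_{h'}(z))\ge1/2$. Therefore
\[
\sum_{h,h'\in S}b(h,h')\le2\sum_z\langle b\psi_z,\psi_z\rangle\le2\sum_z\|\psi_z\|_2^2=2|S| ,
\]
which is (2).
\end{proof}

\begin{lemma}\label{lem:code}
Let $p$ be a fully supported probability measure on a finite set $P$, and let $\eps>0$. There is $\delta\in(0,1/2)$ with the following property. For every finite set $Q$, every sufficiently large $N$, and every probability measure $\sigma$ on $Q^N$, there is a set $\cK\subseteq P^N$ with $|\cK|\le e^{\eps^2N/8}$ such that
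\begin{enumerate}
\item $\cK$ carries a probability measure $\kappa$ under which any $\lfloor\delta N\rfloor$ coordinates are independent with law $p$;
\item for $u\in\cK$ we have $\|\emp(u)-p\|\le\eps$, and for distinct $u,u'\in\cK$ we have $\|\emp(u,u')-p\times p\|\le\eps$;
\item $\sigma\{v:\|\emp(u,v)-p\times\emp(v)\|>\eps\text{ for some }u\in\cK\}\le e^{-\eps^2N/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cK$ consist of $L=\lfloor e^{\eps^2N/8}\rfloor$ independent samples $u^1,\dots,u^L$ from $p^N$. By \eqref{eq:hoeff} and a union bound, (2) holds with probability tending to $1$. By \eqref{eq:hoeff}, the expectation of the left side of (3) is at most $2^{|P||Q|}e^{-3\eps^2N/8}$. So (3) also holds with probability tending to $1$, uniformly in $\sigma$.

Fix an orthonormal basis of the real space $L^2(p)$ that contains the constant $1$. Let $\psi_1=1,\psi_2,\dots,\psi_J$ be the elements of the product basis of $L^2(p^N)$ with at most $\delta N$ non-constant factors. Each is bounded by $R=(\min p)^{-\delta N/2}$, and $J\le\sum_{i\le\delta N}\binom Ni|P|^i$. Choose $\delta$ so small that $JR\le e^{\eps^2N/40}$ for all $N$.

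Consider the matrix $H_{ij}=L^{-1}\sum_l\psi_i(u^l)\psi_j(u^l)$. Its mean is the identity, and each entry has variance at most $R^2/L$. By Chebyshev's inequality, all entries are within $1/(4JR)$ of their means with probability at least $1-16J^4R^4/L$, which tends to $1$. In that case $H$ is within $1/(4R)$ of the identity as an operator on $\ell^1$. So the solution of $Hy=(1,0,\dots,0)$ is within $1/(3R)$ of $(1,0,\dots,0)$ in $\ell^1$. Hence $q=\sum_jy_j\psi_j\ge2/3$ everywhere. The positive measure $\kappa=L^{-1}\sum_lq(u^l)\delta_{u^l}$ has $\int\psi_1\,d\kappa=1$ and $\int\psi_i\,d\kappa=0$ for $i>1$. This is (1).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Write $\bm b=\Gamma\cc(Y,\eta)$. We first describe one step of the construction. Its data are a tame measure $\mu$ on $A^\Gamma$, a non-empty finite set $B\subseteq\Gamma$, a number $\eps\in(0,1/2)$, integers $d,r\ge2$, and a Borel map $\xi$ from $Y$ to a finite set $Q$. For $x\in A^\Gamma$ and $t\in\Gamma$ put
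\[
x[t]=(x(tb))_{b\in B}\in A^B .
\]
Let $p$ be the law of $x[e]$ under $\mu$, and let $P$ be its support. For $s\in\Gamma$ let $p_s$ be the law of $(x[e],(sx)[e])$. By invariance, $p_s$ is also the law of $(x[s],x[e])$. Points of $A^\Gamma\times\{0,1\}^\Gamma$ are written $(x,\omega)$.

\begin{proposition}\label{prop:step}
There are a non-trivial product measure $m$ on $\{0,1\}^\Gamma$, a tame measure $\nu$ on $A^\Gamma\times\{0,1\}^\Gamma$, and a finite set $V\subseteq\Gamma$ with the following properties. The measure $\nu$ agrees with $\mu\times m$ on every set of at most $d$ elements. Moreover, every invariant measure $\nu'$ that agrees with $\nu$ on $V$ satisfies:
\begin{enumerate}
\item[(i)] Under any $2$-fold self-joining of $\nu'$, the law of $(x^1[e],x^2[e])$ is within $10\eps$ of the convex hull of $p\times p$ and the $p_s$, $s\in\Gamma$.
\item[(ii)] Let $n\le r$. Under any pairwise independent $n$-fold self-joining of $\nu'$ whose last $n-1$ coordinates are independent, the law of $(x^1[e],\dots,x^n[e])$ is within $10\eps$ of $p^n$.
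\item[(iii)] Under any joining of $\nu'$ with $\bm b$, the law of $(x[e],\xi(y))$ is within $10\eps$ of a measure of the form $p\times q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\delta$ be given by Lemma \ref{lem:code}, and put $k=\eps^{-2}$ and $\alpha=\delta/4$. Choose neighborhoods
\[
W_0=W_\mu(B,12|B|/\delta),\qquad W\supseteq W_0\cup W_0B^{-1},\qquad Z=Z(W),\qquad W'\supseteq W\cup W_\mu(ZB,1).
\]
Take $\beta\le\delta/4$ small enough for Lemma \ref{lem:hubs}, and let $C$ be given by Lemma \ref{lem:shape}. Put $N=|C|$ and $\theta=k/N$. Since $N\ge\beta^{-2}$, we may assume, by decreasing $\beta$, that $N$ is large enough for Lemma \ref{lem:code}, that $N>k$ and $\delta N>2|W_0|d$, and that
\begin{equation}\label{eq:large}
(r|Z|+|Z|^4)\,\theta^2+2^{|P|^r}e^{-\eps^2N/4}\le\eps\theta .
\end{equation}
Let $m$ and $g$ be given by Lemma \ref{lem:hubs}. Let $\cK\subseteq P^C$ and $\kappa$ be given by Lemma \ref{lem:code}, with $\sigma$ the law of $(\xi(c^{-1}y))_{c\in C}$.

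Write $\bar x=(x[c])_{c\in C}$. Since $C$ is $W'$-separated, the restrictions $x|_{cZB}$, $c\in C$, are independent under $\mu$. In particular $\bar x$ has law $p^C$. Define
\[
\phi(x)=\frac{\kappa(\bar x)}{p^C(\bar x)}-1,\qquad f(x,\omega)=g(\omega)\phi(x),
\]
with $\phi=0$ on the null set where $\bar x\notin P^C$. Then $f$ is local and $f\ge-1$. Expand $\phi$ in a product basis of $L^2(p^C)$. By Lemma \ref{lem:code}(1), it is almost everywhere a linear combination of products
\begin{equation}\label{eq:expand}
\prod_{c\in I}\chi^c(x[c]),\qquad\text{where }I\subseteq C,\quad|I|>\delta N,\quad\int\chi^c\,dp=0 .
\end{equation}

\medskip\noindent{\bf Claim 1.} \emph{Let $S$ be a non-empty finite set of hubs of some $\omega$. Let $G$ be a $U$-local function on $A^\Gamma$, where $|U|\le2N|B||S|$ and $|SC\cap UW_0|\le\delta N|S|/2$. Then $\int G\phi_S\,d\mu=0$.}

\smallskip
Expand each $\phi_h$, $h\in S$, using \eqref{eq:expand}. A term of $\phi_S$ is then a product of more than $\delta N|S|$ factors of mean zero. These are indexed by pairs $(h,c)\in S\times C$, and the factor indexed by $(h,c)$ is $hcB$-local.

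Set aside the factors for which $h'c'\in hcW$ for some other pair $(h',c')\in S\times C$. Here $h'\ne h$, because $C$ is $W$-separated. So by Lemma \ref{lem:hubs}(2) there are at most $\delta N|S|/4$ of them. The remaining factors have distinct sites $hc$. Set aside also those whose site lies in $UW_0$. The sites still left form a $W$-separated set $T$ with $|T|\ge\delta N|S|/4$.

The product of $G$ and the factors set aside is local on a set of size at most $3N|B||S|\le(12|B|/\delta)|T|$. This set misses $TW_0$, because $W\supseteq W_0B^{-1}$. So the term integrates to zero by the choice of $W_0$. This proves Claim 1.

\medskip
The function $f_S$ vanishes unless every element of $S$ is a hub. Integrating first over $x$, we see from Claim 1 that \eqref{eq:star} holds for $\mu\times m$, with $K=2|W_0|/\delta N$. Let $\nu$ be the tame measure given by Lemmas \ref{lem:product} and \ref{lem:riesz}. Since $Kd<1$, it agrees with $\mu\times m$ on sets of at most $d$ elements. By Claim 1 with $U=\emptyset$, the law of $\omega$ under $\nu$ is $m$. Since the density in \eqref{eq:riesz} contains the factor $1+f$,
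\begin{equation}\label{eq:support}
\bar x\in\cK\quad\text{for $\nu$-almost every $(x,\omega)$ with }g(\omega)=1 .
\end{equation}

\medskip\noindent{\bf Claim 2.} \emph{Under $\nu$, conditionally on the event that $Z$ contains no hub, $\bar x$ has law $p^C$. For $s\in Z$, conditionally on the event that $s$ is the only hub in $Z^2$, the law of $x$ agrees with $(1+\phi_s)\mu$ on $CB\cup sCB$.}

\smallskip
Both events are local. Fix $\omega$ in the second event. Let $G$ be $U$-local, where $U=CB\cup sCB$, and let $S$ be a non-empty finite set of hubs other than $s$. For $h\in S$, neither $h$ nor $s^{-1}h$ lies in $Z$. Since $BW_0\subseteq W$,
\[
|hC\cap UW_0|\le a(h)+a(s^{-1}h)\le2\beta N\le\delta N/2 .
\]
The function $\phi_s$ is $U$-local, so Claim 1 gives $\int G(1+\phi_s)\phi_S\,d\mu=0$. Hence for every finite $\Lambda\ni s$,
\[
\int G\prod_{h\in\Lambda}\bigl(1+g_h(\omega)\phi_h\bigr)\,d\mu=\int G(1+\phi_s)\,d\mu .
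\]
Integrating over $\omega$ in the event proves the second assertion. The first is proved in the same way, with $U=CB$ and without the factor $1+\phi_s$.

\medskip
Call $x$ \emph{good} if, for every $u\in\cK$, the measure $\emp(u,\bar x)$ is within $2\eps$ of $p\times p$ or of some $p_s$.

\medskip\noindent{\bf Claim 3.} \emph{The $\nu$-probability that $x$ is not good is at most $\eps\theta$.}

\smallskip
The probability that $Z^2$ contains two or more hubs is at most $|Z|^4\theta^2$. Otherwise one of the disjoint events in Claim 2 occurs.

Suppose that $Z$ contains no hub. Then the $x[c]$ are conditionally independent. For $u\in\cK$ the conditional mean of $\emp(u,\bar x)$ is $\emp(u)\times p$, which is within $\eps$ of $p\times p$.

Suppose instead that $s\in Z$ is the only hub in $Z^2$. Since $sc=cs$, the pairs $(x[sc],x[c])$, $c\in C$, are independent under $\mu$, each with law $p_s$. The density $1+\phi_s$ depends only on $u'=(x[sc])_{c\in C}$, and vanishes unless $u'\in\cK$. Condition also on $u'$. Then the $x[c]$ are independent, and $x[c]$ has law $\pi(u'_c,\cdot)$, where $\pi$ is the transition kernel of $p_s$. So the conditional mean of $\emp(u,\bar x)$ is obtained from $\emp(u,u')$ by applying $\pi$ to the second coordinate. This operation does not increase distances, fixes $p\times p$, and sends the diagonal coupling of $p$ to $p_s$. By Lemma \ref{lem:code}(2), the conditional mean is within $\eps$ of $p\times p$ if $u\ne u'$, and within $\eps$ of $p_s$ if $u=u'$.

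In either case, \eqref{eq:hoeff} and a union bound over $u\in\cK$ show that $x$ fails to be good with conditional probability at most $2^{|P|^2}e^{-3\eps^2N/8}$. Claim 3 now follows from \eqref{eq:large}.

\medskip
Choose a finite $V$ such that $\bar x$ and the functions $g_h$, $h\in Z\cup C^{-1}$, are $V$-local. Let $\nu'$ be an invariant measure that agrees with $\nu$ on $V$. Then \eqref{eq:support}, Claim 3 and the first assertion of Claim 2 hold for $\nu'$, and these functions $g_h$ have the same joint law under $\nu'$ as under $m$.

\medskip\noindent{\bf Claim 4.} \emph{Let $\lambda$ be a joining of $\nu'$ with an action on a space $Y'$. Let $\zeta$ be a Borel map from $Y'$ to a finite set $Q'$, and put $\bar\zeta=(\zeta(c^{-1}y))_{c\in C}$. Let $\cD$ be a convex set of probability measures on $P\times Q'$ such that
\[
\lambda\bigl\{g=1\text{ and }\operatorname{dist}(\emp(\bar x,\bar\zeta),\cD)>2\eps\bigr\}\le\eps\theta .
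\]
Then the law $\lambda_0$ of $(x[e],\zeta(y))$ is within $10\eps$ of $\cD$.}

\smallskip
Let $\tau=\sum_{c\in C}g_{c^{-1}}$ be the number of hubs whose cell contains $e$. Under $m$ it is dominated by $\sum_c\omega(c^{-1})$, which has mean $k$ and variance at most $k$, while $\tau$ has mean at least $(1-\eps)k$. So
\[
\int|\tau-k|\,d\lambda\le\sqrt k+\eps k=2\eps k .
\]
By the invariance of $\lambda$,
\[
\frac1\theta\int g\cdot\emp(\bar x,\bar\zeta)\,d\lambda=\frac1k\int\tau\cdot\delta_{(x[e],\zeta(y))}\,d\lambda .
\]
The right side is within $2\eps$ of $\lambda_0$. Since $(1-\eps)\theta\le\int g\,d\lambda\le\theta$, the left side is within $\eps$ of the conditional mean of $\emp(\bar x,\bar\zeta)$ given $g=1$. By convexity, this conditional mean is within $2\eps+2\eps/(1-\eps)\le6\eps$ of $\cD$. This proves Claim 4.

\medskip
We apply Claim 4 three times, using that $\bar x\in\cK$ when $g=1$.

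For (i), take $\zeta=x^2[e]$, so that $\bar\zeta=\bar x^2$, and let $\cD$ be the convex hull in (i). The hypothesis of Claim 4 is Claim 3 for the second coordinate.

For (ii), take $\zeta=(x^2[e],\dots,x^n[e])$ and $\cD=\{p^n\}$. Let $H$ be the event that none of $\omega^2,\dots,\omega^n$ has a hub in $Z$. By pairwise independence, the probability that $g(\omega^1)=1$ and $H$ fails is at most $r|Z|\theta^2$. By Claim 2 and the independence of the last $n-1$ coordinates, $\bar\zeta$ has conditional law $(p^{n-1})^C$ given $H$. So by \eqref{eq:hoeff}, the probability that $H$ holds and $\|\emp(u,\bar\zeta)-p^n\|>2\eps$ for some $u\in\cK$ is at most $2^{|P|^r}e^{-3\eps^2N/8}$. By \eqref{eq:large}, these two bounds add up to at most $\eps\theta$.

For (iii), take $\zeta=\xi$ and let $\cD$ be the set of all measures $p\times q$. The hypothesis of Claim 4 follows from Lemma \ref{lem:code}(3) and \eqref{eq:large}.
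\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $B_0\subseteq B_1\subseteq\cdots$ be non-empty finite sets with union $\Gamma$. Let $\xi_0,\xi_1,\dots$ be increasingly fine finite Borel partitions that generate the $\sigma$-algebra of $Y$. Put $A_n=\{0,1\}^{n+1}$ and $\eps_n=1/(n+3)$, and let $\mu_0$ be the uniform product measure on $A_0^\Gamma$.

Given a tame measure $\mu_n$ on $A_n^\Gamma$, apply Proposition \ref{prop:step} with $B_n$, $\eps_n$, $\xi_n$, $r=n+2$ and
\[
d=d_n=\max\{n,\ 2|B_n|,\ d_{n-1},\ |V_{n-1}|\},
\]
omitting the last two terms when $n=0$. This gives a tame measure $\mu_{n+1}$ on $A_{n+1}^\Gamma$ and a finite set $V_n$.

For $j\ge n$, the projection of $\mu_{j+1}$ to $A_n^\Gamma$ agrees with that of $\mu_j$ on all sets of at most $d_j$ elements. Since $d_j$ increases to infinity, there is a limiting invariant measure $\mu$ on $X=(\{0,1\}^{\mathbb N})^\Gamma$ such that
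\begin{equation}\label{eq:limit}
\text{the projection of $\mu$ to $A_n^\Gamma$ agrees with $\mu_n$ on all sets of at most $d_n$ elements.}
\end{equation}
Let $\bm a$ be the shift action on $(X,\mu)$. By \eqref{eq:limit}, the projection of $\mu$ to $A_{n+1}^\Gamma$ agrees with $\mu_{n+1}$ on $V_n$, so it satisfies (i)--(iii) of the $n$th step. Since $d_n\ge2|B_n|$, the measures $p$ and $p_s$ of that step are the corresponding marginals of $\mu$ and $\Delta_s$.

\emph{Mixing and freeness.} Consider $l$ cylinder functions on $X$. For large $n$ they are all $B$-local functions on $A_n^\Gamma$, for a fixed finite $B$, and $d_n\ge l|B|$. By \eqref{eq:limit} and the tameness of $\mu_n$, their translates by any $W_{\mu_n}(B,1)$-separated $l$-tuple are independent. So $\bm a$ is mixing of all orders.

On two-point subsets of $\Gamma$, the measure $\mu$ agrees with a product of non-trivial product measures. So the bits $x_i(t)$, for $i\in\mathbb N$ and $t\in\Gamma$, are non-constant and pairwise independent. In particular $\bm a$ is faithful, and therefore free by \cite{TD}.

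After centering, these bits span infinitely many orthogonal copies of the regular representation. On the other hand, each centered cylinder function has a finitely supported matrix coefficient, so it generates a subrepresentation of the regular representation. Thus $L^2_0(X,\mu)$ both contains and is contained in the countably infinite multiple of the regular representation, and the two are unitarily equivalent. This proves (1).

\emph{Self-joinings.} By (i), each $2$-fold self-joining $\lambda$ lies in the weak$^*$ closed convex hull of $\mu\times\mu$ and the $\Delta_s$. By mixing, $\Delta_s\to\mu\times\mu$ as $s\to\infty$. This hull is therefore the image of the compact set of probability measures on the one-point compactification of $\Gamma$, and
\[
\lambda=a_\infty\,\mu\times\mu+\sum_{s\in\Gamma}a_s\Delta_s .
\]
By freeness, $a_s=\lambda\{(x,x'):x'=sx\}$. Since $\lambda$ is invariant, $s\mapsto a_s$ is constant on conjugacy classes. Being summable, it vanishes on the infinite ones. So $\lambda$ is a convex combination of $\mu\times\mu$ and the $\Delta_O$.

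Now let $\lambda$ be a pairwise independent $l$-fold self-joining. By induction on $l$, its last $l-1$ coordinates are independent. Applying (ii) at the $n$th step and letting $n\to\infty$ gives $\lambda=\mu^l$. This proves (2).

\emph{Disjointness.} Let $\lambda$ be a joining of $\bm a$ and $\bm b$. By (iii), the joint law of the $n$th window and $\xi_n$ is within $20\eps_n$ of the product of its marginals. Letting $n\to\infty$ gives $\lambda=\mu\times\eta$. This proves (3).
\end{proof}

\section{An Example}

Actions with minimal self-joinings are a standard source of counterexamples. The following one is due to Rudolph \cite{Ru} in the case of $\mathbb Z$.

\begin{example}
Let $\Gamma$ be a non-amenable exact ICC group, and let $\bm a=\Gamma\cc(X,\mu)$ be as in Theorem \ref{thm:main}. Let $\bm c$ be the factor of $\bm a\times\bm a$ formed by the sets invariant under the flip $(x_1,x_2)\mapsto(x_2,x_1)$. The mixing actions $\bm a$ and $\bm c$ are not disjoint, since $F(x_1)$ is correlated with $F(x_1)+F(x_2)$ for any non-constant bounded $F$. Nevertheless they have no non-trivial common factor.

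Indeed, $\bm a$ is prime, so a non-trivial common factor would give a flip-invariant factor map $\pi:X^2\to X$. The law of $(x_1,\pi)$ is an ergodic self-joining, so it is either the diagonal or the product. In the first case $\pi=x_1$, and by symmetry $\pi=x_2$, which is absurd. So $x_1$, $x_2$ and $\pi$ are pairwise independent, and hence independent. This is impossible, because $\pi$ is a function of $(x_1,x_2)$.
\end{example}

\section{A Question}

Non-amenability is essential to the construction, since it is what makes the overlapping constraints consistent. Exactness is used only to select the hubs by a \emph{local} rule. Without it, one can still obtain conclusions (1) and (2) of Lemma \ref{lem:hubs} by summing over cycles of every length, but the resulting function $g$ need not be local and Lemma \ref{lem:riesz} no longer applies.

\begin{question}
Does every countably infinite group have a free mixing action with minimal self-joinings? Does every countably infinite group with no non-trivial finite normal subgroup have a free prime action?
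\end{question}

\begin{thebibliography}{ADJS}

\bibitem[ADJS]{ADJS} T. Amrutam, A. Dudko, Y. Jiang and A. Skalski, \emph{Invariant von Neumann subalgebras of crossed products and tensor products}, arXiv:2610.19023.

\bibitem[Ba]{Ba} L. Bartholdi, \emph{Amenability of groups is characterized by Myhill's theorem}, with an appendix by D. Kielak, J. Eur. Math. Soc. 21 (2019).

\bibitem[BO]{BO} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Graduate Studies in Mathematics 88, Amer. Math. Soc., 2008.

\bibitem[Da]{Da} A. I. Danilenko, \emph{Mixing actions of the Heisenberg group}, Ergodic Theory Dynam. Systems 34 (2014); arXiv:1112.5248.

\bibitem[dJR]{dJR} A. del Junco and D. J. Rudolph, \emph{On ergodic actions whose self-joinings are graphs}, Ergodic Theory Dynam. Systems 7 (1987).

\bibitem[GHW]{GHW} E. Guentner, N. Higson and S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. Inst. Hautes \'Etudes Sci. 101 (2005).

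\bibitem[Ki]{Ki} J. L. King, \emph{Joining-rank and the structure of finite rank mixing transformations}, J. Analyse Math. 51 (1988).

\bibitem[Or]{Or} D. S. Ornstein, \emph{On the root problem in ergodic theory}, Proc. Sixth Berkeley Sympos. Math. Statist. Probab., Vol. II, 1972.

\bibitem[Ra]{Ra} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983).

\bibitem[Ru]{Ru} D. J. Rudolph, \emph{An example of a measure preserving map with minimal self-joinings, and applications}, J. Analyse Math. 35 (1979).

\bibitem[Sa]{Sa} H. Sako, \emph{Property A and the operator norm localization property for discrete metric spaces}, J. Reine Angew. Math. 690 (2014).

\bibitem[SS]{SS} M. Sipser and D. A. Spielman, \emph{Expander codes}, IEEE Trans. Inform. Theory 42 (1996).

\bibitem[Ta]{Ta} R. M. Tanner, \emph{A recursive approach to low complexity codes}, IEEE Trans. Inform. Theory 27 (1981).

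\bibitem[Th]{Th} A. Thom, \emph{A remark about the spectral radius}, Int. Math. Res. Not. IMRN (2015).

\bibitem[TD]{TD} R. D. Tucker-Drob, \emph{Mixing actions of countable groups are almost free}, Proc. Amer. Math. Soc. 143 (2015).

\end{thebibliography}

\end{document}
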